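\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{convention}[lemma]{Convention}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\M}{\mathcal M}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimP}{\dim_{\mathrm P}}
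\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,itemsep=3pt}
\title[Cartesian powers of subrings]{Cartesian Powers of Subrings of the Reals\\and Their Hausdorff Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We work in ZFC and assume no measurability. We prove that for every
subring \(R\) of \(\R\) there is \(c\in[0,\infty]\) such that
\(\dimH R^n=\max\{n-c,0\}\) for all \(n\). In particular, a ring of
dimension \(\alpha>0\) has powers of dimension exactly \(n-1+\alpha\),
and \(\lim_n n^{-1}\dimH R^n\) is always \(0\) or \(1\). In this form,
the zero--one law for Borel rings holds for all rings, including the
fields of intermediate dimension constructed under CH or \(V=L\). The
proof rests on a sum-product theorem for arbitrary sets. We also show
that under CH every value of \(c\) is attained by a real closed field,
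so the formula cannot be strengthened.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let \(R\) be a subring of \(\R\), and let \(R^n\subseteq\R^n\) be its
\(n\)-th Cartesian power. We ask what closure under addition and
multiplication says about Hausdorff dimension when nothing is assumed
about the definability of \(R\). It need not restrict the number
\(\alpha=\dimH R\), so we consider the whole sequence of dimensions
of the powers. The product inequalities give
\begin{equation}\label{eq:range}
             n\alpha\le\dimH R^n\le n-1+\alpha.
\end{equation}
Our first main theorem shows that the upper bound is attained for every
\(n\) as soon as \(\alpha>0\), and it also describes the powers of
rings of dimension zero. In all cases the sequence is determined by one
real parameter.

The question comes from the ring problem of Erd\H{o}s and Volkmann.
They found Borel additive groups of each dimension \(\alpha\in[0,1]\)
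\cite{EV66}, and the corresponding problem for rings and fields is posed
in \cite{Erd79}. Borel rings have dimension \(0\) or \(1\), by work of
Edgar and Miller \cite{EM03} and of Bourgain \cite{Bou03}. In fact all
powers of a proper analytic subring have dimension zero
\cite[Theorem~1]{EM03}. The zero--one law does not survive beyond the
analytic sets. Mauldin \cite{Mau16} obtained subfields of every dimension
from the continuum hypothesis (CH), and Wang \cite{Wan26b} showed that
under \(V=L\) they can be coanalytic and real closed. The next theorem
identifies a rigidity that all these rings nevertheless retain.

\begin{maintheorem}[Powers of subrings]\label{thm:A}
Let \(R\subseteq\R\) be closed under addition and multiplication. There
is a unique \(c=c(R)\in[0,\infty]\) such that
\[
          \dimH R^n=\max\{n-c,0\}\qquad\text{for every }n\ge1.
\]
\end{maintheorem}

We call \(c(R)\) the \emph{codimension} of \(R\). The theorem of Edgar
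and Miller says that proper analytic subrings have infinite codimension.

\begin{corollary}[A zero--one law for all rings]\label{cor:zero-one}
Let \(R\) be any subring of \(\R\).
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If \(\dimH R=\alpha>0\), then \(\dimH R^n=n-1+\alpha\) for all \(n\).
\item The limit \(\lim_n n^{-1}\dimH R^n\) exists and is \(0\) or \(1\).
\item If \(\dimH R^2=2\dimH R\), then \(\dimH R\) is \(0\) or \(1\).
\end{enumerate}
\end{corollary}

\begin{corollary}[Packing dimension]\label{cor:packing}
If some power of a subring \(R\) has positive Hausdorff dimension, then
\(R\) has packing dimension \(1\). The hypothesis holds whenever \(\R\)
has countable transcendence degree over the fraction field of \(R\).
\end{corollary}

\begin{corollary}[Definable sets]\label{cor:definable}
Let \(F\) be an elementary substructure of an o-minimal expansion of the
real field; for example, let \(F\) be a real closed subfield of \(\R\).
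If \(X\subseteq\R^n\) is nonempty and definable over \(F\), then
\[
          \dimH(X\cap F^n)=\max\{\dim X-c(F),0\}.
\]
\end{corollary}

Multiplication is essential in these statements. The \(n\)-th power of
the group of dimension \(\alpha\) in \cite{EV66} has dimension
\(n\alpha\). Among earlier results, the closest that we know is the
Furstenberg set theorem of Ren and Wang \cite{RW23}. The set \(R^2\)
meets every line \(y=ax+b\) with \(a,b\in R\) in a set of dimension at
least \(\alpha\), so for \(\alpha>0\) their theorem gives
\(\dimH R^2\ge\min\{3\alpha,1+\alpha\}\). This is the case \(n=2\),
\(\alpha\ge1/2\) of Corollary~\ref{cor:zero-one}(1). Our proof does not
use it. The zero--one law of \cite{Wan26a}, for rings closed under
binary interleaving, is a special case of
Corollary~\ref{cor:zero-one}(3); see Remark~\ref{rem:interleaving}.

Theorem~\ref{thm:A} follows from a statement about arbitrary sets. Call
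a polynomial map \emph{positive} if its coefficients are nonnegative
integers and it has no constant term.

\begin{maintheorem}[Polynomial images of arbitrary sets]\label{thm:B}
Let \(d,n\ge1\), \(0<s<d\) and \(\varepsilon>0\). There are \(N\ge1\)
and a positive polynomial map \(P:(\R^d)^N\to\R^n\) such that
\[
              \dimH P(A^N)\ge n-(d-s)-\varepsilon
\]
for every set \(A\subseteq\R^d\) with \(\dimH A>s\).
\end{maintheorem}

Thus the codimension of \(A\) is lost only once, however large \(n\) is.
Our last theorem shows that this loss cannot be avoided.

\begin{maintheorem}[Fields of prescribed codimension]\label{thm:C}
Assume \textup{CH}. For every \(c\in[0,\infty]\) there is a real closed
subfield \(F\) of \(\R\) with \(c(F)=c\).
\end{maintheorem}

For \(c<1\), Theorem~\ref{thm:A} shows that the fields of dimension
\(1-c\) in \cite{Mau16,Wan26b} have codimension \(c\). The new examples
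are those with \(1\le c<\infty\), which have dimension zero and have a
power of positive dimension. Additive groups of the latter kind can be
Borel \cite{Yu26}, but rings cannot.

The obstacle to proving Theorem~\ref{thm:B} is that Frostman's lemma is
not available for arbitrary sets. A small cover of \(P(A^N)\) may catch
different tuples at different scales, and no one scale need catch a
large product set. We show instead that one scale supports a random
tuple in which each term satisfies a Frostman bound \emph{conditionally
on its predecessors}. Such tuples are Euclidean analogues of the block
sources of Chor and Goldreich \cite{CG88}. For bit strings, deterministic
condensers for these sources were constructed by Doron, Moshkovitz, Oh
and Zuckerman \cite{DMOZ23}, and for long blocks by Goodman, Li and
Zuckerman \cite{GLZ24}, who also showed that the output must inherit the
entropy gap of one block. Theorems~\ref{thm:B} and~\ref{thm:C} parallel
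these results. Their constructions do not apply here, because our
condenser must be built from real addition and multiplication alone.

The proof has two steps. First we obtain a long output whose entropy is
nearly maximal per coordinate. For independent terms this follows from
Bourgain's Fourier decay for multiplicative convolutions \cite{Bou10},
in the version of Orponen, de~Saxc\'e and Shmerkin \cite{OdSS23},
together with Kaufman's projection argument \cite{Kau68}. To remove
independence, we use one late term in many outputs. That term holds a
bounded amount of information, so by the chain rule it is almost
independent of most of the earlier groups. In the second step the long
output supplies the coefficients of polynomials, which we evaluate at
one further term. Interpolation shows that only the entropy missing from
this last term is missing from the result.

Section~\ref{sec:preliminaries} collects the tools that we quote.
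Section~\ref{sec:sources} passes from sets to random tuples, and
Section~\ref{sec:entropy} carries out the first step.
Section~\ref{sec:AB} carries out the second and proves
Theorems~\ref{thm:A} and~\ref{thm:B} with their corollaries.
Theorem~\ref{thm:C} is proved in Section~\ref{sec:C}, and
Section~\ref{sec:remarks} contains remarks and questions.

\section{Preliminaries}\label{sec:preliminaries}

We write \(|\cdot|\) for the maximum norm and for the length of an
interval. Logarithms have base \(2\). A \emph{dyadic cube of level}
\(j\ge0\) in \(\R^d\) is a translate of \([0,2^{-j})^d\) by a point of
\(2^{-j}\Z^d\). The side of a cube \(Q\) is \(\ell(Q)\). For \(s>0\) and
\(E\subseteq\R^d\), put
\[
 \M^s(E)=\inf\Bigl\{\sum_i\ell(Q_i)^s:
          E\subseteq\bigcup_iQ_i,\ Q_i\text{ dyadic}\Bigr\}.
\]
This content is countably subadditive on all sets, and it has the same
null sets as \(s\)-dimensional Hausdorff measure. Bi-Lipschitz maps
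change it by a bounded factor. For arbitrary nonempty sets we have
\begin{equation}\label{eq:product}
       \dimH(E\times E')\le\dimH E+\dimP E',
\end{equation}
where \(\dimP\) is packing dimension; see \cite{Fal14}.

The finite stage of Frostman's construction needs no measurability.

\begin{lemma}\label{lem:frostman}
Let \(E\) be a nonempty subset of a dyadic cube of level \(0\), and let
\(m\ge0\). There is a measure \(\nu\) on a finite subset of \(E\), with
at most one atom in each dyadic cube of level \(m\), such that
\(\nu(E)\ge\M^s(E)\) and \(\nu(Q)\le\ell(Q)^s\) for all dyadic \(Q\)
of level at most \(m\).
\end{lemma}

\begin{proof}
Put mass \(2^{-ms}\) at one point of \(E\) in each cube of level \(m\)
that meets \(E\). Go through the levels \(m-1,\ldots,0\), and whenever a
cube \(Q\) has mass greater than \(\ell(Q)^s\), scale the measure on
\(Q\) down to that mass. At the end each point of \(E\) lies in a cube
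with \(\nu(Q)=\ell(Q)^s\). The maximal such cubes are disjoint and cover
\(E\).
\end{proof}

All entropies below are of random variables with finitely many values.
We use Shannon entropy \(H\), mutual information \(I\), and their chain
rules as in \cite{CT06}. If \(\PP,\QQ\) are probability measures on a
finite set, the data processing inequality for relative entropy gives
\begin{equation}\label{eq:change}
      \PP(B)\log\frac1{\QQ(B)}\le D(\PP\,\|\,\QQ)+1
\end{equation}
for every event \(B\) with \(\QQ(B)>0\). For random variables \(Z\) and
\(Y=(Y_1,\ldots,Y_K)\), define
\[
 \Delta(Z;Y)=\sum_{j=1}^KI(Y_j;Z,Y_1,\ldots,Y_{j-1})
            =H(Z)+\sum_{j=1}^KH(Y_j)-H(Z,Y).
\]
This is the relative entropy of the law of \((Z,Y)\) with respect to the
product of the laws of \(Z,Y_1,\ldots,Y_K\). It is zero when \(K=0\).

The one deep result that we use is the following.

\begin{theorem}[Bourgain; Orponen--de~Saxc\'e--Shmerkin]\label{fact:decay}
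For every \(\sigma\in(0,1)\) there are an integer \(p\ge2\) and
\(\tau,\varepsilon_0,\rho_0>0\) with the following property. Let
\(0<\rho\le\rho_0\), and let \(\nu_1,\ldots,\nu_p\) be Borel probability
measures on \([-1,1]\) such that
\(\nu_i(J)\le\rho^{-\varepsilon_0}|J|^\sigma\) for all intervals \(J\)
with \(|J|\ge\rho\). Then, for \(|\xi|=1/\rho\),
\[
 \Bigl|\int e^{-2\pi i\xi x_1\cdots x_p}\,
           d\nu_1(x_1)\cdots d\nu_p(x_p)\Bigr|\le|\xi|^{-\tau}.
\]
\end{theorem}

This is the main theorem of \cite{OdSS23}, applied with \(p>2/\sigma\)
and all exponents equal to \(\sigma/2\). The hypothesis there is a bound
\(\rho^{-\epsilon}\) on the \(\sigma/2\)-energy of each measure smoothed
at scale \(\rho\). Our hypothesis bounds this energy by
\(O(\rho^{-\varepsilon_0})\), so one may take
\(\varepsilon_0=\epsilon/2\).

\section{Sources in arbitrary sets}\label{sec:sources}

\begin{convention}\label{conv:scale}
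In Sections~\ref{sec:sources}--\ref{sec:AB} we fix \(d\ge1\),
\(s\in(0,d)\), and a dyadic cube \(Q_0\subseteq\R^d\) of level \(0\).
The integer \(m\) tends to infinity, \(\delta=2^{-m}\), and
\(\Lambda=Q_0\cap\delta\Z^d\). For a point \(x\) of any Euclidean space,
\([x]\) is the dyadic cube of level \(m\) containing \(x\).
The symbols \(O(\cdot)\), \(o(\cdot)\) and the phrase ``for large \(m\)''
may depend on all fixed data, including \(Q_0\), but are uniform in the
measures and random variables considered. The polynomial maps that we
construct never depend on \(Q_0\).
\end{convention}

\begin{definition}\label{def:source}
A \emph{source} is a random tuple \(X=(X_1,\ldots,X_N)\in\Lambda^N\)
such that, almost surely,
\[
        \PP(X_i\in Q\mid X_1,\ldots,X_{i-1})\le m^2\ell(Q)^s
\]
for every \(i\) and every dyadic cube \(Q\) of level at most \(m\).
\end{definition}

We record three immediate properties of a source \(X\).
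\begin{enumerate}[label=\textup{(S\arabic*)}]
\item For \(0\le i<N\), conditionally on any value of
      \((X_1,\ldots,X_i)\), every subsequence of
      \((X_{i+1},\ldots,X_N)\) is a source.
\item \(H(X_i)\le dm\) and
      \(H(X_i\mid X_1,\ldots,X_{i-1})\ge sm-2\log m\).
\item \(\PP(X\in Q)\le m^{2N}\ell(Q)^{sN}\) for every dyadic cube
      \(Q\subseteq\R^{dN}\) of level at most \(m\).
\end{enumerate}

\begin{proposition}\label{prop:transfer}
Let \(P:(\R^d)^N\to\R^n\) be a polynomial map. Suppose that, for large
\(m\), every source \(X\) of length \(N\) satisfies \(H([P(X)])\ge tm\).
Then \(\dimH P(A^N)\ge t\) for every \(A\subseteq Q_0\) with
\(\dimH A>s\).
\end{proposition}

\begin{proof}
For \(\lambda>0\), define by recursion on \(N\) when a set
\(T\subseteq Q_0^N\) is \emph{\(\lambda\)-large}. For \(N=0\) this means
that \(T\) is nonempty. For \(N\ge1\) it means that
\[
    \M^s\bigl(\{x\in Q_0:T_x\text{ is }\lambda\text{-large}\}\bigr)\ge\lambda,
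\]
where \(T_x\subseteq Q_0^{N-1}\) is the section with first term \(x\).
If \(T=\bigcup_mT_m\) is \(\lambda\)-large and
\(\sum_m\lambda_m<\lambda\), then some \(T_m\) is \(\lambda_m\)-large.
Indeed, by induction the set in the display is covered by the sets
\(\{x:(T_m)_x\text{ is }\lambda_m\text{-large}\}\), and \(\M^s\) is
countably subadditive. The set \(A^N\) is \(\lambda\)-large for
\(\lambda=\M^s(A)>0\).

Suppose that \(\dimH P(A^N)<t'<t\). For each \(i\ge1\), choose a dyadic
cover of \(P(A^N)\) with \(\sum\ell(Q)^{t'}\le2^{-i}\). Let \(S_m\) be
the union of all cubes of level \(m\) in these covers. It consists of at
most \(2^{t'm}\) cubes, and every point of \(P(A^N)\) lies in \(S_m\)
for infinitely many \(m\). Put \(T_m=A^N\cap P^{-1}(S_m)\). For every
\(m_0\) we have \(A^N=\bigcup_{m\ge m_0}T_m\). Since
\(\sum_{m\ge m_0}m^{-2}<\lambda\) for large \(m_0\), the set \(T_m\) is
\(m^{-2}\)-large for arbitrarily large \(m\).

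Fix such an \(m\). Apply Lemma~\ref{lem:frostman} to the set of \(x\)
for which \((T_m)_x\) is \(m^{-2}\)-large, and choose \(X_1'\) according
to the normalized measure. Continue in the same way inside the section
at \(X_1'\). This gives a random tuple \(X'\in T_m\) obeying the
inequalities of Definition~\ref{def:source}. Let \(X_i\in\Lambda\) be
the lower corner of \([X_i']\). At each step there is at most one atom
in each cube, so \((X_1,\ldots,X_i)\) determines
\((X_1',\ldots,X_i')\). Hence \(X\) is a source. Finally,
\(P(X)\) lies within \(O(\delta)\) of \(S_m\), so
\(H([P(X)])\le t'm+O(1)\). For large \(m\) this is a contradiction.
\end{proof}

\section{Outputs of nearly full entropy}\label{sec:entropy}

The aim of this section is the following statement.

\begin{proposition}\label{prop:rate}
For every \(\eta>0\) there are \(N,k\ge1\) and a positive polynomial map
\(G:(\R^d)^N\to\R^k\) such that, for large \(m\), every source \(X\) of
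length \(N\) satisfies
\[
                     H([G(X)])\ge(1-\eta)km.
\]
\end{proposition}

We first turn independent scalar variables into an almost uniformly
distributed one.

\begin{lemma}\label{lem:smoothing}
Let \(\sigma,\eta\in(0,1)\). There are \(\gamma>0\), \(v\ge1\), and a
positive polynomial \(\varphi:\R^v\to\R\) with the following property,
for every fixed \(U\ge1\) and large \(m\). If \(\nu_1,\ldots,\nu_v\) are
probability measures on \([-U,U]\) with
\(\nu_i(J)\le2\delta^{-\gamma}|J|^\sigma\) for all intervals \(J\) of
length at least \(\delta\), then the image \(\lambda\) of
\(\nu_1\times\cdots\times\nu_v\) under \(\varphi\) satisfies
\[
          \lambda(J)=O(\delta^{-\eta}|J|)\qquad(|J|\ge\delta).
\]
\end{lemma}

\begin{proof}
Take \(p,\tau,\varepsilon_0\) from Theorem~\ref{fact:decay}, and an
integer \(q\ge2/\tau\). Put \(\gamma=\eta\varepsilon_0/2\), \(v=pq\), and
\[
             \varphi(x)=\sum_{i=1}^q\prod_{j=1}^px_{i,j}.
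\]
As \(\varphi\) is homogeneous, we may divide all variables by \(U\).
The measures then live on \([-1,1]\), and the hypothesis holds with
\(2U\) in place of \(2\). Let \(\delta^{-\eta}\le|\xi|\le\delta^{-1}\)
and \(\rho=1/|\xi|\). For large \(m\) we have \(\rho\le\rho_0\) and
\(2U\delta^{-\gamma}\le\delta^{-2\gamma}\le\rho^{-\varepsilon_0}\).
Theorem~\ref{fact:decay}, applied to each of the \(q\) independent
summands, gives \(|\widehat\lambda(\xi)|\le|\xi|^{-2}\). The usual
concentration inequality now yields, for \(|J|\ge\delta\),
\[
 \lambda(J)=O\Bigl(|J|\int_{|\xi|\le1/|J|}|\widehat\lambda(\xi)|\,d\xi\Bigr)
           =O(\delta^{-\eta}|J|).\qedhere
\]
\end{proof}

The terms of a source are vectors, and any given linear form may be
constant on the range of a term. We therefore use many forms. Put
\[
       u_a(x)=\sum_{i=1}^da^{i-1}x_i\quad(a=1,2,\ldots),
       \qquad\sigma=\frac{s}{4d}.
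\]
Any \(d\) of the forms \(u_a\) are linearly independent.

\begin{lemma}\label{lem:forms}
For every \(\gamma>0\) there is \(b=b(\gamma,d)\) with the following
property, for every fixed \(k\) and large \(m\). If \(\mu\) is the law
of a source of length one, there are sets
\(\Gamma_1,\ldots,\Gamma_k\subseteq\Lambda\) such that
\(\sum_{a=1}^k\mu(\Lambda\setminus\Gamma_a)\le b\) and
\[
     \mu\{x\in\Gamma_a:u_a(x)\in J\}\le\delta^{-\gamma}|J|^\sigma
\]
for every \(a\le k\) and every interval \(J\) with \(|J|\ge\delta\).
\end{lemma}

\begin{proof}
Choose an integer \(h\ge0\) with \(2^{-h}<\gamma\), and let
\(j_i=\lceil2^{-i}m\rceil\) for \(0\le i\le h\). Say that \(x\) is
\emph{\((a,j)\)-heavy} if
\[
          \mu\{x':|u_a(x')-u_a(x)|\le2^{-j}\}>2^{-2\sigma j}.
\]
Let \(\Gamma_a\) consist of the points of \(\Lambda\) that are not
\((a,j_i)\)-heavy for any \(i\).

The values of \(u_a\) at the \((a,j)\)-heavy points are covered by at
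most \(2^{2\sigma j}\) intervals of length \(4\cdot2^{-j}\), as one sees
from a maximal subset with gaps greater than \(2\cdot2^{-j}\). So the
points that are \((a,j)\)-heavy for \(d\) given distinct values of \(a\)
lie in \(O(2^{2\sigma dj})=O(2^{sj/2})\) dyadic cubes of level \(j\).
Their measure is \(O(m^22^{-sj/2})\), which is \(o(1)\) when \(j\) is
one of the \(j_i\). Outside a set of measure \(o(1)\), a point is
therefore missing from at most \((h+1)(d-1)\) of the sets \(\Gamma_a\).
The first assertion follows with \(b=(h+1)d\).

For the second, note that \(2^{-j_h}\ge\delta^\gamma\) for large \(m\).
Hence the bound is trivial if \(|J|>2^{-j_h}\). Otherwise let \(i\) be
least with \(|J|\le2^{-j_i}\). Since \(j_0=m\) and \(j_{i-1}\le2j_i\)
for \(i\ge1\), we have \(|J|\ge2^{-2j_i}\). If \(J\) contains
\(u_a(x)\) for some \(x\in\Gamma_a\), then
\(\mu(u_a^{-1}(J))\le2^{-2\sigma j_i}\le|J|^\sigma\).
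\end{proof}

We shall prove Proposition~\ref{prop:rate} by starting with an estimate
that has an error term for dependence, and removing that term one
variable at a time.

\begin{definition}\label{def:attainable}
For \(\beta\in\R\) and \(K\ge0\), the pair \((\beta,K)\) is
\emph{attainable} if there are \(N,k\ge1\), \(C\ge0\), and a positive
polynomial map \(g:(\R^d)^{N+K}\to\R^k\), all independent of \(Q_0\),
such that for large \(m\) every source
\((Z,Y)=(Z_1,\ldots,Z_N,Y_1,\ldots,Y_K)\) satisfies
\begin{equation}\label{eq:attainable}
          H([g(Z,Y)]\mid Y)\ge\beta km-C\,\Delta(Z;Y).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:start}
For every \(\eta\in(0,1/5)\) there is \(K\) such that \((1-5\eta,K)\) is
attainable.
\end{lemma}

\begin{proof}
Take \(\gamma,v,\varphi\) from Lemma~\ref{lem:smoothing} and then \(b\)
from Lemma~\ref{lem:forms}. Choose integers
\[
       L\ge1/s,\qquad K=dLv,\qquad k\ge Kb/\eta,\qquad N=kL.
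\]
Divide \(Z\) into consecutive groups \(Z^{(1)},\ldots,Z^{(k)}\) of \(L\)
terms, each regarded as a vector in \(\R^{dL}\). Divide \(Y\) into
\(dL\) groups of \(v\) terms. Define \(\theta_a(Y)\in\R^{dL}\) by
letting its \(i\)-th coordinate be
\(\varphi(u_a(Y_{j_1}),\ldots,u_a(Y_{j_v}))\), where
\(Y_{j_1},\ldots,Y_{j_v}\) is the \(i\)-th group. Put
\[
        g_a(Z,Y)=\theta_a(Y)\cdot Z^{(a)}\qquad(1\le a\le k).
\]
The map \(g=(g_1,\ldots,g_k)\) is positive.

Let \((Z,Y)\) be a source with law \(\PP\), and let \(\QQ\) be the
product of the laws of \(Z,Y_1,\ldots,Y_K\). By (S1),
Lemma~\ref{lem:forms} applies to the law \(\mu_j\) of each \(Y_j\); call
the resulting sets \(\Gamma_{j,a}\). Put
\[
  \Gamma^{(a)}=\prod_{j=1}^K\Gamma_{j,a},\qquad
  \pi_a=\PP(Y\notin\Gamma^{(a)}),\qquad\text{so that}\qquad
  \sum_{a=1}^k\pi_a\le Kb\le\eta k.
\]
Fix \(a\), and write \(W_a=[g_a(Z,Y)]\) and \(V_a=(Z^{(<a)},Y)\). For
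each value \(\omega\) of \(V_a\), let
\[
       S(\omega)=\{w:\PP(W_a=w\mid V_a=\omega)\ge\delta^{1-3\eta}\},
\]
with \(S(\omega)=\varnothing\) if \(\PP(V_a=\omega)=0\). This set has at
most \(\delta^{3\eta-1}\) elements. Consider the event
\[
           B_a=\{Y\in\Gamma^{(a)},\ W_a\in S(V_a)\}.
\]
We claim that
\begin{equation}\label{eq:rare}
                   \QQ(B_a)\le\delta^{\eta/2}.
\end{equation}

To prove this, work under \(\QQ\) and condition on a value of
\(Z^{(<a)}\). Then \(Z^{(a)}\) is a source independent of \(Y\). Let
\(Z',Z''\) be independent copies of it. By (S3) and \(sL\ge1\), the
probability that \(|Z'-Z''|\le2^{-j}\) is \(O(m^{2L}2^{-j})\) for
\(0\le j\le m\). Therefore
\begin{equation}\label{eq:energy}
     \mathbf E\,\frac1{\max\{|Z'-Z''|,\delta\}}=O(m^{2L+1}).
\end{equation}
For \(\theta\in\R^{dL}\), let \(\chi(\theta)\) be the probability that
\([\theta\cdot Z']=[\theta\cdot Z'']\). By the Cauchy--Schwarz
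inequality, the square of the conditional probability of \(B_a\) is at
most
\begin{equation}\label{eq:CS}
   \delta^{3\eta-1}\int_{\Gamma^{(a)}}\chi(\theta_a(y))\,
                    d(\mu_1\times\cdots\times\mu_K)(y).
\end{equation}
Add a multiple of Lebesgue measure on \([0,1]\) to the image of
\(\mu_j|_{\Gamma_{j,a}}\) under \(u_a\), so as to obtain a probability
measure. These measures satisfy the hypothesis of
Lemma~\ref{lem:smoothing}. Since \(\chi\ge0\), the integral in
\eqref{eq:CS} is at most \(\mathbf E\chi(\Theta)\), where \(\Theta\) is
a random vector with independent coordinates, each lying in any given
interval \(J\) with \(|J|\ge\delta\) with probability
\(O(\delta^{-\eta}|J|)\). For \(0<|z|\le1\), condition on all
coordinates of \(\Theta\) except one in which \(z\) is largest. This
shows that \(|\Theta\cdot z|\le\delta\) has probability
\(O(\delta^{1-\eta}/|z|)\). Using the trivial bound when \(|z|<\delta\),
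and then \eqref{eq:energy}, we get
\[
          \mathbf E\chi(\Theta)=O(m^{2L+1}\delta^{1-\eta}).
\]
So \eqref{eq:CS} is \(O(m^{2L+1}\delta^{2\eta})\), and
\eqref{eq:rare} holds for large \(m\).

Write \(\Delta=\Delta(Z;Y)=D(\PP\,\|\,\QQ)\). From \eqref{eq:change} and
\eqref{eq:rare} we obtain \(\PP(B_a)\le2(\Delta+1)/(\eta m)\). By the
definition of \(S\),
\[
 H(W_a\mid V_a)\ge(1-3\eta)m\,\PP(W_a\notin S(V_a))
    \ge(1-3\eta)m-\pi_am-\frac{2(\Delta+1)}\eta.
\]
The variables \(W_1,\ldots,W_{a-1}\) are functions of \(V_a\). Thus the
chain rule gives, for large \(m\),
\[
 H([g(Z,Y)]\mid Y)\ge\sum_{a=1}^kH(W_a\mid V_a)
                  \ge(1-5\eta)km-\frac{2k}\eta\,\Delta.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:absorb}
If \(K\ge1\) and \((\beta,K)\) is attainable, then \((\beta',K-1)\) is
attainable for every \(\beta'<\beta\).
\end{lemma}

\begin{proof}
Let \(N,k,C,g\) witness that \((\beta,K)\) is attainable, and choose
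\(r\ge1\) with \(Cd/(rk)\le\beta-\beta'\). Consider a source
\((Z^{(1)},\ldots,Z^{(r)},Y_1,\ldots,Y_K)\), where each \(Z^{(i)}\) has
\(N\) terms. Regroup it as
\[
 \widetilde Z=(Z^{(1)},\ldots,Z^{(r)},Y_1),\qquad
 \widetilde Y=(Y_2,\ldots,Y_K),
\]
and put
\(\widetilde g(\widetilde Z,\widetilde Y)=(g(Z^{(i)},Y))_{i\le r}\in\R^{rk}\).

By (S1), the tuple \((Z^{(i)},Y)\) is a source conditionally on each
value of \(Z^{(<i)}\). Apply \eqref{eq:attainable} and average over
these values. We obtain
\[
 H([g(Z^{(i)},Y)]\mid Y,Z^{(<i)})\ge\beta km-C\Delta_i,
 \qquad
 \Delta_i=\sum_{j=1}^KI(Y_j;Z^{(i)},Y_{<j}\mid Z^{(<i)}).
\]
For \(j\ge2\), the \(j\)-th term of \(\Delta_i\) is at most
\(I(Y_j;Z^{(1)},\ldots,Z^{(r)},Y_{<j})\). These upper bounds add up to
\(\Delta(\widetilde Z;\widetilde Y)\). The terms with \(j=1\) are
summed over \(i\) by the chain rule:
\[
       \sum_{i=1}^rI(Y_1;Z^{(i)}\mid Z^{(<i)})\le H(Y_1)\le dm.
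\]
Consequently
\begin{align*}
 H([\widetilde g(\widetilde Z,\widetilde Y)]\mid\widetilde Y)
  &\ge\sum_{i=1}^rH([g(Z^{(i)},Y)]\mid Y,Z^{(<i)})\\
  &\ge\beta rkm-Cdm-Cr\,\Delta(\widetilde Z;\widetilde Y)
   \ge\beta'rkm-Cr\,\Delta(\widetilde Z;\widetilde Y).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rate}]
By Lemma~\ref{lem:start}, the pair \((1-\eta/2,K)\) is attainable for
some \(K\). After \(K\) applications of Lemma~\ref{lem:absorb}, so is
\((1-\eta,0)\). For \(K=0\), inequality \eqref{eq:attainable} is the
required one.
\end{proof}

\section{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:AB}

Proposition~\ref{prop:rate} loses a small amount of entropy in each
coordinate, but gives no control of the number \(k\) of coordinates.
Interpolation converts it into a bound in any prescribed dimension.

\begin{proposition}\label{prop:gap}
For every \(n\ge1\) and \(\varepsilon>0\) there are \(N\ge1\) and a
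positive polynomial map \(P:(\R^d)^N\to\R^n\) such that, for large
\(m\), every source \(X\) of length \(N\) satisfies
\[
               H([P(X)])\ge(n-d+s-\varepsilon)m.
\]
\end{proposition}

\begin{proof}
Let \(\eta=\varepsilon/(2nd)\), and take \(G:(\R^d)^{N_0}\to\R^k\) from
Proposition~\ref{prop:rate}. Put \(N=ndN_0+1\) and \(M=ndk\). Write a
source of length \(N\) as \((X',Y)\), where \(Y\) is its last term.
Apply \(G\) to each of the \(nd\) consecutive groups of \(N_0\) terms
in \(X'\), and call the combined output \(Z\in\R^M\). By (S1) and the
chain rule,
\begin{equation}\label{eq:Z}
                     H([Z])\ge(1-\eta)Mm.
\end{equation}
Index the coordinates of \(\R^M\) by triples \((a,j,e)\) with
\(1\le a\le n\), \(1\le j\le d\) and \(0\le e<k\). For \(z\in\R^M\) and
\(y=(y_1,\ldots,y_d)\in\R^d\), put
\[
   \Phi(z,y)=\Bigl(\sum_{j=1}^d\sum_{e=0}^{k-1}z_{a,j,e}\,(y_j)^e
             \Bigr)_{1\le a\le n},
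\]
and define \(P(X',Y)=\Phi(Z,Y)\). This is a positive polynomial map.

Let \(Y^1,\ldots,Y^k\) be conditionally independent copies of \(Y\)
given \(X'\). Write \(\bar Y=(Y^1,\ldots,Y^k)\) and
\(\bar W=(W^1,\ldots,W^k)\), where \(W^i=[\Phi(Z,Y^i)]\). Each \(W^i\)
has the law of \([P(X',Y)]\). We claim that
\begin{equation}\label{eq:fiber}
             H([Z]\mid\bar Y,\bar W)\le(M-nk)m+o(m).
\end{equation}

Put \(\rho=2^{-\lceil\sqrt m\rceil}\). Let \(\Omega\) be the event that
for every \(i\) there is a coordinate \(j(i)\) with
\[
     |Y^i_{j(i)}-Y^{i'}_{j(i)}|\ge\rho\qquad\text{for all }i'\ne i.
\]
If this fails for \(i\), then \(Y^i\) lies within \(\rho\) of one of at
most \((k-1)^d\) points determined by the other copies. Conditioning on
\(X'\) and on those copies, we find
\(\PP(\Omega^c)=O(m^2\rho^s)=o(1)\).

Fix a value \((y^1,\ldots,y^k)\) of \(\bar Y\) for which \(\Omega\)
holds, and consider the linear map
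\[
        T:\R^M\to\R^{nk},\qquad Tz=(\Phi(z,y^i))_{i\le k}.
\]
The polynomial
\[
    y\longmapsto\prod_{i'\ne i}
       \frac{y_{j(i)}-y^{i'}_{j(i)}}{y^i_{j(i)}-y^{i'}_{j(i)}}
\]
involves one coordinate only, has degree \(k-1\), and has coefficients
of size \(O(\rho^{1-k})\). It equals \(1\) at \(y^i\) and \(0\) at the
other \(y^{i'}\). Hence \(T\) has a right inverse of norm
\(O(\rho^{1-k})\). The preimage under \(T\) of a cube of level \(m\)
therefore lies within \(O(\rho^{1-k}\delta)\) of an affine subspace of
dimension \(M-nk\). Since \(Z\) ranges over a fixed bounded set, each
value of \(\bar W\) leaves
\(O(\delta^{-(M-nk)}\rho^{(1-k)M})\) possibilities for \([Z]\). Off
\(\Omega\) there are \(O(\delta^{-M})\) possibilities. As \(\Omega\) is
determined by \(\bar Y\), this proves \eqref{eq:fiber}.

We now estimate \(H([Z],\bar Y)\) in two ways. Since \(Z\) is a function
of \(X'\), property (S2) and \eqref{eq:Z} give
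\[
 H([Z],\bar Y)\ge H([Z])+kH(Y\mid X')\ge(1-\eta)Mm+ksm-o(m).
\]
On the other hand, by (S2) and \eqref{eq:fiber},
\begin{align*}
 H([Z],\bar Y)&\le H(\bar Y)+H(\bar W)+H([Z]\mid\bar Y,\bar W)\\
              &\le kdm+kH([P(X',Y)])+(M-nk)m+o(m).
\end{align*}
Comparing the two bounds and dividing by \(k\), we obtain
\[
         H([P(X',Y)])\ge(n-d+s-\eta nd)m-o(m).
\]
Since \(\eta nd=\varepsilon/2\), the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take \(P\) from Proposition~\ref{prop:gap}; it does not depend on
\(Q_0\). If \(\dimH A>s\), choose \(Q_0\) with \(\dimH(A\cap Q_0)>s\),
and apply Proposition~\ref{prop:transfer} to \(A\cap Q_0\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put \(c_n=n-\dimH R^n\) for \(n\ge1\), and \(c_0=0\). Since
\(R^{n+1}\subseteq R^n\times\R\), inequality \eqref{eq:product} shows
that \(c_n\le c_{n+1}\). If all powers have dimension zero, take
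\(c=\infty\). Otherwise let \(d\) be least with \(\dimH R^d>0\), and put
\(c=c_d\).

A positive polynomial map sends tuples from \(R\) to tuples from \(R\).
Theorem~\ref{thm:B}, applied to \(A=R^d\), therefore gives
\(\dimH R^n\ge n-d+s-\varepsilon\) whenever \(0<s<\dimH R^d\) and
\(\varepsilon>0\). Thus \(c_n\le c\) for every \(n\), and by
monotonicity \(c_n=c\) for \(n\ge d\). In that range,
\(\dimH R^n=n-c>0\). For \(n<d\) we have \(\dimH R^n=0\) and
\(c\ge c_{d-1}=d-1\ge n\). This proves the formula, and the formula
determines \(c\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zero-one}]
If \(\alpha>0\), the case \(n=1\) of Theorem~\ref{thm:A} gives
\(c=1-\alpha\), which proves (1). The limit in (2) is \(1\) when
\(c<\infty\) and \(0\) otherwise. For (3), if \(\alpha>0\), then
\(2\alpha=1+\alpha\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:packing}]
By \eqref{eq:product}, \(\dimH R^n\le n\dimP R\). If \(c(R)<\infty\),
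letting \(n\to\infty\) gives \(\dimP R=1\).

Suppose that \(\R\) is algebraic over the field generated by \(R\) and
a countable set \(B\), where \(R\ne\{0\}\). After clearing denominators,
each real is a simple root of a polynomial whose coefficients are
\(R\)-linear combinations of monomials in \(B\). There are countably
many choices of degree and monomials. For each choice, the implicit
function theorem covers the simple roots by countably many Lipschitz
functions of the coefficients from \(R\). So \(\R\) is a countable union
of Lipschitz images of subsets of powers of \(R\), and some power has
positive dimension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:definable}]
By \(C^1\) cell decomposition \cite[Chapter~7]{vdD98}, \(X\) is a finite
union of cells definable over \(F\). A cell of dimension \(e\ge1\) is
mapped by a coordinate projection onto a nonempty open set
\(V\subseteq\R^e\), with a \(C^1\) inverse definable over \(F\). Since
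\(F\) is definably closed, its \(F\)-points correspond to
\(V\cap F^e\), and the correspondence preserves Hausdorff dimension.
Countably many rational translates of \(V\cap F^e\) cover \(F^e\), so
this dimension is \(\max\{e-c(F),0\}\). Take the maximum over the cells.
\end{proof}

\section{Proof of Theorem~\ref{thm:C}}\label{sec:C}

The field \(\R\) has codimension \(0\), and the real algebraic numbers
have codimension \(\infty\). Fix \(0<c<\infty\), and put
\[
          d=\lfloor c\rfloor+1,\qquad s=d-c.
\]
Then \(0<s\le1\) and \(s<d\). By Theorem~\ref{thm:A}, it suffices to
find a real closed field \(F\) with \(\dimH F^d=s\).

As in \cite{Mau16,Wan26b}, we adjoin generators along a recursion of
length \(\omega_1\) while keeping the generated points inside a fixed
approximation set. The new difficulty is that definable maps
\(\R^d\to\R^d\) may have rank strictly between \(0\) and \(d\), a case
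that the hypotheses of \cite{Wan26b} exclude. We deal with such a map by
placing the generator near one of its fibers. This is possible because
the fibers have dimension at least \(1\), and \(s\le1\).

Enumerate the points of \(\R^d\) with algebraic coordinates as
\(a_1,a_2,\ldots\), and define open sets
\[
 O_j=\bigcup_{m\ge j}\ \bigcup_{v\in2^{-m}\Z^d}\{x:|x-v|<2^{-dm/s}\}
      \ \cup\ \bigcup_{i\ge1}\{x:|x-a_i|<2^{-i-j}\}.
\]
Let \(E=\bigcap_{j\ge1}O_j\). For \(t>s\), the \(t\)-dimensional content
of the part of \(O_j\) in a fixed bounded set is
\[
     O\Bigl(\sum_{m\ge j}2^{dm(1-t/s)}+\sum_{i\ge1}2^{-(i+j)t}\Bigr),
\]
which tends to zero as \(j\to\infty\). Hence \(\dimH E\le s\).

The next definition and lemma are a local form of Falconer's large
intersection principle \cite{Fal94}. We include the proof.

\begin{definition}\label{def:full}
Let \(0<t<s\). An open set \(U\subseteq\R^d\) is \emph{\(t\)-full at}
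\(x\) if there are \(b>0\) and a neighborhood \(V\) of \(x\) such that
the interior of every dyadic cube \(Q\subseteq V\) contains a compact
set \(C\subseteq U\) with \(\M^t(C)\ge b\,\ell(Q)^t\).
\end{definition}

\begin{lemma}\label{lem:intersection}
If each of the open sets \(U_1,U_2,\ldots\) is \(t\)-full at Lebesgue
almost every point, then \(\dimH\bigcap_iU_i\ge t\).
\end{lemma}

\begin{proof}
We construct measures \(\mu_i\) of total mass greater than \(1/2\), with
decreasing compact supports, such that \(\mu_i(Q)\le\ell(Q)^t\) for all
dyadic \(Q\). Each will have a density that is constant on the dyadic
cubes of some level, and for \(i\ge1\) the support of \(\mu_i\) will lie
in \(U_i\). Let \(\mu_0\) be Lebesgue measure on \([0,1)^d\).

Suppose that \(\mu=\mu_{i-1}\) is given, with density at most \(D\).
Choose a compact set of \(\mu\)-measure greater than \(1/2\) at all of
whose points \(U_i\) is \(t\)-full. By compactness there is \(b>0\) such
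that, for all large \(j\), the condition in Definition~\ref{def:full}
holds for every cube of level \(j\) meeting this set. Take \(j\) so
large that also \(D2^{-jd}\le b2^{-jt}\) and the density of \(\mu\) is
constant on cubes of level \(j\).

For each such cube \(Q\) with \(\mu(Q)>0\), take the compact set \(C\)
given by fullness. Apply Lemma~\ref{lem:frostman} to \(C\), with
exponent \(t\), at a level so fine that the closures of the cubes
meeting \(C\) lie in \(U_i\) and in the interior of \(Q\). Spread each
atom uniformly over its cube. Since \(t\le d\), the resulting measure
gives mass at most \(\ell(Q')^t\) to every dyadic \(Q'\). Its total mass
is at least \(b2^{-jt}\ge\mu(Q)\), so we may scale it down to have mass
\(\mu(Q)\). Let \(\mu_i\) be the sum of these measures. For a dyadic
cube \(Q'\) of level at most \(j\) we have \(\mu_i(Q')\le\mu(Q')\), and
for smaller cubes the required bound holds by construction.

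A weak limit point of the \(\mu_i\) has mass at least \(1/2\), is
supported in \(\bigcap_iU_i\), and gives mass \(O(r^t)\) to balls of
radius \(r\). The mass distribution principle completes the proof.
\end{proof}

\begin{lemma}\label{lem:extension}
Let \(F_0\) be a countable real closed subfield of \(\R\) with
\(F_0^d\subseteq E\). For \(z\in\R^d\), let \(F_z\) be the real closure
in \(\R\) of \(F_0(z_1,\ldots,z_d)\). Then
\[
           \dimH\{z\in\R^d:F_z^d\subseteq E\}\ge s.
\]
\end{lemma}

\begin{proof}
Each point of \(F_z^d\) is \(h(z)\) for a semialgebraic map
\(h:\R^d\to\R^d\) defined over \(F_0\), and there are countably many
such maps. Each \(h\) is \(C^1\) and has locally constant rank on an
open set \(V_h\) with Lebesgue null complement. By
Lemma~\ref{lem:intersection}, it suffices to show that the open set
\(V_h\cap h^{-1}(O_j)\) is \(t\)-full at every \(x\in V_h\), for all
\(h\), all \(j\) and all \(t\in(0,s)\).

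By the rank theorem there is a bi-Lipschitz chart \(\psi\) near \(x\)
of one of two kinds. If \(h\) has rank \(d\) near \(x\), then
\(\psi=h\). Otherwise \(h\circ\psi^{-1}\) does not depend on the last
coordinate. In both cases, for every small dyadic cube \(Q\) near \(x\),
the image of the interior of \(Q\) contains a closed cube \(Q'\) whose
side \(r\) is at least a fixed multiple of \(\ell(Q)\). It is enough to
find a compact set \(C'\subseteq Q'\) with
\(h(\psi^{-1}(C'))\subseteq O_j\) such that \(\M^t(C')\) is at least a
fixed multiple of \(r^t\).

If the rank is less than \(d\), choose \(q\in\Q^d\) such that
\(\psi(q)\) lies in the middle half of \(Q'\). Let \(C'\) be the segment
of length \(r/4\) centered at \(\psi(q)\) and parallel to the last axis.
On \(\psi^{-1}(C')\) the map \(h\) has the constant value
\(h(q)\in F_0^d\subseteq O_j\). Since \(t\le1\), we have
\(\M^t(C')\ge(r/4)^t\).

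If the rank is \(d\), choose \(m\ge j\) with \(2^{-m}\le r/10\) and
\(2^{-m(s-t)}\le r^{d-t}\), and put \(w=2^{-dm/s}<2^{-m}\). Let \(C'\)
be the union of the closed cubes of side \(w\) centered at the points of
\(2^{-m}\Z^d\) in the middle half of \(Q'\). Then \(C'\subseteq O_j\).
Consider normalized Lebesgue measure on \(C'\), and a set of diameter
\(\rho\le r\). If \(\rho\ge2^{-m}\), this set has mass
\(O((\rho/r)^d)\). If \(\rho<2^{-m}\), it has mass
\[
     O\bigl(\min\{1,(\rho/w)^d\}\,w^sr^{-d}\bigr)=O(\rho^sr^{-d}).
\]
In both cases the mass is \(O((\rho/r)^t)\), with a constant depending
only on \(d\). This gives the required lower bound for \(\M^t(C')\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Using CH, list the \(G_\delta\) subsets of \(\R^d\) of dimension less
than \(s\) as \((N_\xi)_{\xi<\omega_1}\). We define an increasing chain
of countable real closed fields \(F_\xi\) with \(F_\xi^d\subseteq E\).
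Start with the real algebraic numbers, and take unions at limit stages.
Given \(F_\xi\), Lemma~\ref{lem:extension} supplies \(z\notin N_\xi\)
such that the real closure \(F_{\xi+1}\) of \(F_\xi(z_1,\ldots,z_d)\)
satisfies \(F_{\xi+1}^d\subseteq E\).

The union \(F\) of the chain is real closed and \(F^d\subseteq E\), so
\(\dimH F^d\le s\). Every set of dimension less than \(s\) is contained
in some \(N_\xi\), whereas \(F^d\) is contained in none. Hence
\(\dimH F^d=s>0\), and Theorem~\ref{thm:A} gives \(c(F)=d-s=c\).
\end{proof}

\section{Remarks and questions}\label{sec:remarks}

\begin{remark}[Sharpness]
Assume CH, let \(0<s<d\), and take a field \(F\) of codimension
\(d-s\). The set \(A=F^d\) has dimension \(s\), and every image of a
power of \(A\) under a rational polynomial map into \(\R^n\) has
dimension at most \(\max\{n-d+s,0\}\). Thus the loss \(d-s\) in
Theorem~\ref{thm:B} is optimal. Theorems~\ref{thm:A} and~\ref{thm:C}
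together list all sequences \((\dimH R^n)_{n\ge1}\) that occur under CH.
\end{remark}

\begin{remark}[The coanalytic fields]
Under \(V=L\), the field of dimension \(\alpha\in(0,1]\) constructed in
\cite{Wan26b} has codimension \(1-\alpha\). The last question of that
paper asks, among other things, which pairs of Hausdorff and packing
dimensions occur for proper coanalytic subrings. By
Corollary~\ref{cor:packing}, the pairs with positive first coordinate
are exactly \((\alpha,1)\) with \(0<\alpha\le1\). If \(F\) is one of the
real closed examples, then \(F+iF\) is a coanalytic algebraically closed
subfield of \(\C\) of dimension \(1+\alpha\).
\end{remark}

\begin{remark}[Binary interleaving]\label{rem:interleaving}
Suppose that a subring \(R\) contains the real obtained by interleaving
the binary digits of any two points of \(R\cap[0,1)\). A dyadic interval
of length \(4^{-j}\) containing this real determines a square of side
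\(2^{-j}\) containing the pair. Hence \(\dimH R^2\le2\dimH R\), and
equality holds by \eqref{eq:range}. Corollary~\ref{cor:zero-one}(3) then
recovers the zero--one law of \cite{Wan26a}.
\end{remark}

\begin{remark}[The role of the real field]
The analogue of Theorem~\ref{thm:A} is false in \(\mathbb F_q((t))\),
where the \(n\)-th power of the closed subfield \(\mathbb F_q((t^2))\)
has dimension \(n/2\). In our proof, the absence of such subfields
enters through Theorem~\ref{fact:decay}.
\end{remark}

Theorem~\ref{thm:A} describes the rings that exist, and says nothing
about whether CH can be removed from the constructions. It does suggest
the following questions.

\begin{question}
Does ZFC prove that, if some subring of \(\R\) has finite positive
codimension, then every \(c\in(0,\infty)\) is the codimension of a
subring?
\end{question}

\begin{question}
Assume \(V=L\). Can the fields in Theorem~\ref{thm:C} be chosen
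coanalytic when \(1\le c<\infty\)?
\end{question}

\begin{question}
Let \(\Gamma\) be an arbitrary dense subgroup of a connected simple Lie
group \(G\). Is there \(c\in[0,\infty]\) such that
\(\dimH\Gamma^n=\max\{n\dim G-c,0\}\) for all Cartesian powers
\(\Gamma^n\)? Does the corresponding formula hold for dense subrings of
\(\C\) and of \(\Q_p\)?
\end{question}

\end{document}
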